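\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm,top=2.5cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\large\bfseries
Riemannian approximation of polyhedra with curvature bounded above
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Which spaces are limits of Riemannian manifolds with sectional
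curvature bounded above and injectivity radius bounded below? Lytchak and
Nagano showed that all iterated spaces of directions of such a limit are
spheres. We prove that the converse fails, even locally and for polyhedral
metrics, in every dimension $n\ge 4$. There are $\CAT(1)$ counterexamples on
every closed PL $n$--manifold, and there are closed counterexamples which are
locally $\CAT(0)$ or locally $\CAT(-1)$. The reason is a new property of limit
spaces: the complement of a round sphere in a space of directions has the
homotopy type of a sphere.
\end{abstract}

\section{Introduction}

A basic problem of metric geometry is to decide which singular spaces with a
curvature bound are limits of smooth manifolds with a curvature bound. For
two-sided bounds it was solved by Nikolaev (see~\cite{BN}). For one-sided bounds
much less is known, even for polyhedra. In the case of a lower bound we refer to
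Kapovitch's restrictions on noncollapsed limits~\cite{Kap}, and
to~\cite{LMPS,Pet} for the polyhedral side of the problem. This paper is about
upper bounds.

\medskip

A proper metric space $X$ is a \emph{Riemannian limit of dimension~$n$} if it is
a pointed Gromov--Hausdorff limit of complete Riemannian $n$--manifolds with
sectional curvature at most~$\kappa$ and injectivity radius at least~$r$, for
some $\kappa\in\R$ and $r>0$. We do not require $\kappa$ to be the best
curvature bound of~$X$.

Lytchak and Nagano~\cite{LN2} proved that a Riemannian limit is a topological
manifold, and that its spaces of directions, their spaces of directions, and so
on, are all homeomorphic to spheres. A compact limit is moreover homeomorphic
to the manifolds close to it, so it has a smooth structure. This raises the
question whether there is any further obstruction. Suppose that $X$ has
curvature bounded above, and that all its iterated spaces of directions are
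spheres. Is $X$ a Riemannian limit, at least near each of its points? To our
knowledge this was open already for polyhedral metrics on PL manifolds, where
the condition on spaces of directions is automatic.

A related question of Gromov asks whether a closed locally $\CAT(0)$ manifold
carries \emph{some} Riemannian metric of nonpositive curvature. Negative answers
were given by Davis and Januszkiewicz~\cite{DJ} in dimensions at least~$5$, and
by Davis, Januszkiewicz and Lafont~\cite{DJL} and Stadler~\cite{Sta} in
dimension~$4$. These arguments concern the fundamental group and the geometry
at infinity. They do not apply to approximating metrics, whose curvature may be
positive.

\medskip

We answer the first question in the negative. Call a point $x\in X$
\emph{obstructed} if no neighborhood of~$x$ is isometric to an open subset of a
Riemannian limit. A space with an obstructed point is not a Riemannian limit.

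\begin{mainthm}[Corollary \ref{cor:examples}(i)]
\label{A}
Every closed PL manifold of dimension $n\ge4$ has a PL triangulation with a
piecewise spherical $\CAT(1)$ metric which has an obstructed point.
\end{mainthm}

This applies in particular to the $4$--sphere. Stronger curvature assumptions
do not help:

\begin{mainthm}[Corollary \ref{cor:examples}(ii),(iii)]
\label{B}
For every $n\ge4$ there are closed PL $n$--manifolds with a piecewise Euclidean
locally $\CAT(0)$ metric, and with a piecewise hyperbolic locally $\CAT(-1)$
metric, which have an obstructed point.
\end{mainthm}

In dimension~$4$, the space of directions at the obstructed point is a
$3$--sphere with a knotted closed geodesic of length~$2\pi$. Such spheres were
introduced for Gromov's question in~\cite{DJL}. Our main result says that they
cannot appear in a Riemannian limit. We write $\Sigma_xX$ for the space of
directions of $X$ at~$x$.

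\begin{mainthm}[Corollary \ref{cor:unknotted}]
\label{C}
Let $X$ be a Riemannian limit of dimension~$n$, let $x\in X$, and let
$S\subset\Sigma_xX$ be isometric to the unit sphere $\Sp^{k-1}$, where
$1\le k\le n-1$. Then $\Sigma_xX\setminus S$ is homotopy equivalent to
$\Sp^{n-k-1}$.
\end{mainthm}

The sphere $S$ spans a flat in the tangent cone. The difficulty is that the
approximating manifolds need not contain any totally geodesic submanifold close
to this flat, and that their curvature has no lower bound. We replace the flat
by a simplex of centers of mass. Roughly, an equality case in a comparison
inequality forces this simplex to be smoothly embedded, and convexity alone then
determines the topology of its complement.

\medskip

Finally, the obstruction persists when the flat is destroyed.

\begin{mainthm}[Corollary \ref{cor:stable}]
\label{D}
There is a $\CAT(0)$ cone homeomorphic to~$\R^4$, with all iterated spaces of
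directions homeomorphic to spheres, whose vertex is obstructed and lies in no
flat plane.
\end{mainthm}

In Section~\ref{sec:flag} we construct the polyhedra. The short
Section~\ref{sec:limits} collects what we need about limit spaces. In
Section~\ref{sec:flats} we state a theorem on flats in limit cones and derive
Theorems~\ref{A}--\ref{D} from it. That theorem is proved in
Section~\ref{sec:simplices}.

\medskip\noindent\textbf{Convention.} Riemannian manifolds are smooth and have
no boundary, and simplicial complexes are finite. Spaces of directions carry the
angle metric. We put $\Sp^{-1}=\emptyset$.

\section{Flag spheres with a knotted equator}
\label{sec:flag}

In this section we build the spaces of Theorems~\ref{A} and~\ref{B}.

A simplicial complex is \emph{flag} if any pairwise adjacent vertices span a
simplex. A subcomplex is \emph{full} if it contains every simplex spanned by its
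vertices. The \emph{all-right} metric makes every simplex spherical, with edges
of length~$\pi/2$. By Gromov's lemma, the all-right metric of a flag complex is
$\CAT(1)$, and a cubical complex with flag vertex links is locally $\CAT(0)$
(see \cite[Chapter II.5]{BH}).

\begin{lemma}
\label{lem:relative}
Let $C$ be a subcomplex of a simplicial complex~$K$. If $C$ is flag, then $K$
has a flag subdivision which contains $C$ as a full subcomplex.
\end{lemma}

\begin{proof}
Take the derived subdivision of $K$ relative to~$C$. Its vertices are the
vertices of~$C$ and the barycenters $\hat\tau$ of the simplices $\tau\notin C$.
Its simplices are the joins $\sigma*\hat\tau_1*\cdots*\hat\tau_s$, where
$\sigma$ is empty or a simplex of~$C$, $s\geq 0$, and
$\sigma\subset\tau_1\subsetneq\cdots\subsetneq\tau_s$. Thus $C$ is full.

Consider a set of pairwise adjacent vertices. Those in $C$ span a simplex
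$\sigma$ of~$C$, since $C$ is flag. The others, if any, come from a chain
$\tau_1\subsetneq\cdots\subsetneq\tau_s$. Every vertex of $\sigma$ lies
in~$\tau_1$, hence $\sigma\subset\tau_1$, and the set spans a simplex.
\end{proof}

For $n=4$ the following is a weak form of a construction in~\cite{DJL}. The
weak form has a short proof, which we include.

\begin{proposition}
\label{prop:sphere}
For every $n\ge4$ there is a flag PL triangulation $L_n$ of the $(n-1)$--sphere
whose all-right metric contains an isometric copy $S_n$ of $\Sp^{n-3}$, such
that $\pi_1(L_n\setminus S_n)$ is not abelian.
\end{proposition}

\begin{proof}
There is a triangulation of the $3$--sphere in which a cycle of three edges is a
trefoil knot (see \cite{HZ,Lut}). Subdivide one of these edges, obtaining a
cycle $S_4$ of four edges. Lemma~\ref{lem:relative} gives a flag
subdivision~$L_4$ in which $S_4$ is full.

At a vertex $v$ of $S_4$, its two neighbors on $S_4$ give nonadjacent vertices
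of the link of~$v$. Nonadjacent vertices of an all-right complex are at distance
at least~$\pi$. Hence $S_4$ is a closed local geodesic of length~$2\pi$. In a
$\CAT(1)$ space local geodesics of length at most $\pi$ are geodesics, so $S_4$
is isometric to~$\Sp^1$. The trefoil group $\pi_1(L_4\setminus S_4)$ is not
abelian.

For $n>4$, let $O$ be the join of $n-4$ copies of~$\Sp^0$, which is a unit
sphere in its all-right metric. Put $L_n=L_4*O$ and $S_n=S_4*O$. Then $L_n$ is
flag, $S_n$ is isometric to $\Sp^{n-3}$, and $L_n\setminus S_n$ deformation
retracts to $L_4\setminus S_4$.
\end{proof}

\begin{proposition}
\label{prop:spaces}
Let $n\ge4$. The all-right sphere $L_n$ is a space of directions of
\begin{enumerate}
\item[(i)] a flag PL triangulation of any given closed PL $n$--manifold, with
its all-right metric;
\item[(ii)] a closed PL $n$--manifold with a piecewise Euclidean locally
$\CAT(0)$ metric;
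\item[(iii)] a closed PL $n$--manifold with a piecewise hyperbolic locally
$\CAT(-1)$ metric.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Form the connected sum of a PL triangulation of the manifold with the
suspension of~$L_n$, along an $n$--simplex containing the south pole. The result
is a PL triangulation of the same manifold. The closed star of the north pole is
the cone over~$L_n$, which is flag. Apply Lemma~\ref{lem:relative} to this cone.
The link of the north pole does not change.

(ii) Let $V$ be the vertex set of~$L_n$. Take the union of all faces of the cube
$[0,1]^V$ whose coordinate directions span a simplex of~$L_n$ (see
\cite[Chapter~1]{Dav}). All vertex links of this cubical complex are~$L_n$.

(iii) The strict hyperbolization of Charney and Davis \cite[Section~7]{CD} turns
a closed, locally $\CAT(0)$, cubical PL manifold into a closed PL manifold with
a piecewise hyperbolic locally $\CAT(-1)$ metric. Every vertex link of the
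former is a space of directions of the latter. Apply it to the manifold
from~(ii).
\end{proof}

A space of directions of a polyhedral PL manifold is a polyhedral PL sphere. By
induction, all iterated spaces of directions of the spaces in
Proposition~\ref{prop:spaces} are spheres.

\section{Limit spaces and their tangent cones}
\label{sec:limits}

Here we recall some known facts, starting with the result quoted in the
introduction.

\begin{theorem}[{Lytchak--Nagano \cite[Theorem 1.3]{LN2}}]
\label{thm:LN}
A Riemannian limit of dimension $n$ is a topological $n$--manifold, its spaces
of directions are homeomorphic to $\Sp^{n-1}$, and all its iterated spaces of
directions are homeomorphic to spheres.
\end{theorem}

A Riemannian limit $X$ is locally compact, has curvature bounded above, and its
geodesics are locally extendable. Hence the rescalings of $(X,x)$ converge to
the tangent cone at~$x$. This is the Euclidean cone over $\Sigma_xX$, and it is
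a proper $\CAT(0)$ space (see~\cite{LN1}).

\begin{defin}
A sequence $(M_i,p_i)$ of pointed complete Riemannian $n$--manifolds is
\emph{almost Hadamard} if the injectivity radii tend to infinity and the
sectional curvatures are at most $\kappa_i$, where $\kappa_i\to0$. A
\emph{limit cone of dimension~$n$} is a proper $\CAT(0)$ Euclidean cone $Y$,
with vertex~$o$, such that $(Y,o)$ is the limit of such a sequence.
\end{defin}

Rescaling and passing to a diagonal sequence gives the following.

\begin{obs}
\label{obs:blowup}
Tangent cones of a Riemannian limit of dimension $n$ are limit cones of
dimension~$n$. A proper $\CAT(0)$ cone which is a pointed limit of limit cones
of dimension $n$, based at their vertices, is again such a cone.
\end{obs}

Fix an almost Hadamard sequence converging to a limit cone $(Y,o)$. Let
$B_i\subset M_i$ and $B\subset Y$ be the closed balls of radius $10$ around
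$p_i$ and~$o$. By the Hessian and Rauch comparison theorems, the following holds
for large~$i$.
\begin{enumerate}
\item[(H1)] Any two points of $B_i$ are joined by a unique shortest geodesic,
which lies in~$B_i$. For $z\in B_i$, the function $\frac12d(z,\cdot)^2$ is
smooth on~$B_i$, and its Hessian is at least $\frac12$ times the metric.
\item[(H2)] For $x\in B_i$, the map $\exp_x^{-1}\colon B_i\to T_xM_i$ is
Lipschitz with a constant which tends to~$1$, uniformly in~$x$.
\end{enumerate}
We extend the metrics of $B_i$ and $B$ to their disjoint union, so that
$d(p_i,o)$ and the Hausdorff distance between $B_i$ and $B$ are at most
$\eps_i$, where $0<\eps_i\to0$.

\begin{lemma}
\label{lem:transfer}
For large $i$ there are continuous maps $g_i\colon B\to B_i$ and
$g_i'\colon B_i\to B$ which move every point by at most $9\eps_i$.
\end{lemma}

\begin{proof}
Cover $B$ by finitely many open balls of radius $2\eps_i$, with centers~$a_l$,
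and take a subordinate partition of unity~$\psi_l$. Choose $b_l\in B_i$ with
$d(a_l,b_l)\le\eps_i$. Let $g_i(a)$ be the minimum point on $B_i$ of
$\sum_l\psi_l(a)\,d(b_l,\cdot)^2$. It is unique by~(H1), hence it depends
continuously on~$a$. The points $b_l$ with $\psi_l(a)>0$ lie within $3\eps_i$
of~$a$, so the minimum is at most $(6\eps_i)^2$. Therefore $g_i(a)$ lies within
$6\eps_i$ of one of them, and within $9\eps_i$ of~$a$. The map $g_i'$ is
constructed in the same way, using that $B$ is $\CAT(0)$.
\end{proof}

\section{Flats in limit cones}
\label{sec:flats}

All our results follow from the next theorem.

\begin{theorem}
\label{thm:main}
Let $Y$ be a limit cone of dimension~$n$, and let $E\subset Y$ be an isometric
copy of $\R^k$ which is a subcone, where $k\ge1$. Then $k\le n$, and for every
compact set $A\subset Y\setminus E$ the inclusion $A\to Y\setminus E$ is
homotopic to a composition
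$$A\longrightarrow\Sp^{n-k-1}\longrightarrow Y\setminus E.$$
\end{theorem}

We postpone the proof to Section~\ref{sec:simplices} and first draw the
consequences. Suppose that $Y$ is the cone over~$\Sigma$, and that
$S\subset\Sigma$ is isometric to $\Sp^{k-1}$. Then the cone $E$ over $S$ is
isometric to~$\R^k$, and $Y\setminus E=(\Sigma\setminus S)\times(0,\infty)$.
Thus the conclusion of the theorem holds for compact subsets of
$\Sigma\setminus S$.

\begin{cor}
\label{cor:abelian}
If the cone over $\Sigma$ is a limit cone, of any dimension, and
$S\subset\Sigma$ is isometric to a unit sphere, then every path component of
$\Sigma\setminus S$ has abelian fundamental group.
\end{cor}

\begin{proof}
Let $A$ be the union of two loops with a common base point. Up to a change of
base point, the image of $\pi_1(A)$ lies in the image of the fundamental group
of a sphere. Hence the classes of the two loops commute.
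\end{proof}

\begin{cor}[Theorems \ref{A} and \ref{B}]
\label{cor:examples}
Each of the spaces {\rm(i), (ii), (iii)} of Proposition~\ref{prop:spaces} has an
obstructed point.
\end{cor}

\begin{proof}
Take a point whose space of directions is~$L_n$. If it were not obstructed, then
the cone over $L_n$ would be a tangent cone of a Riemannian limit, hence a limit
cone by Observation~\ref{obs:blowup}. This contradicts
Corollary~\ref{cor:abelian} and Proposition~\ref{prop:sphere}.
\end{proof}

Note that Theorem~\ref{thm:LN} was not used so far. It enters in the next two
corollaries.

\begin{cor}[Theorem \ref{C}]
\label{cor:unknotted}
Let $X$ be a Riemannian limit of dimension~$n$, and let $S\subset\Sigma_xX$ be
isometric to $\Sp^{k-1}$, where $1\le k\le n-1$. Then $\Sigma_xX\setminus S$ is
homotopy equivalent to $\Sp^{n-k-1}$.
\end{cor}

\begin{proof}
Put $U=\Sigma_xX\setminus S$ and $s=n-k-1$. By Theorem~\ref{thm:LN}, the space
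$U$ is the complement of an embedded $(k-1)$--sphere in an $(n-1)$--sphere.
Hence it is a manifold with the homology of~$\Sp^s$. Apply
Theorem~\ref{thm:main} to a compact set carrying a generator of
$\widetilde H_s(U)=\Z$. We get a map $\gamma\colon\Sp^s\to U$ which is onto on
$\widetilde H_s$, and so is an isomorphism on all homology groups.

By Theorem~\ref{thm:main} again, every map from a sphere to $U$ factors through
$\Sp^s$ up to homotopy. If $s\ge2$, then $U$ is therefore simply connected. If
$s\le1$, then all higher homotopy groups of $U$ vanish. For $s=0$ both
components of $U$ are also simply connected, and for $s=1$ we have
$\pi_1(U)=H_1(U)$ by Corollary~\ref{cor:abelian}. In each case $\gamma$ is a
homotopy equivalence by Whitehead's theorem.
\end{proof}

For $\lambda\ge1$, let $\lambda L_4$ be the sphere $L_4$ with its length metric
multiplied by~$\lambda$, and let $Y_\lambda$ be the Euclidean cone over it.

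\begin{cor}[Theorem \ref{D}]
\label{cor:stable}
For all $\lambda>1$ sufficiently close to~$1$, the cone $Y_\lambda$ has the
properties listed in Theorem~\ref{D}.
\end{cor}

\begin{proof}
The sphere $\lambda L_4$ is $\CAT(\lambda^{-2})$. Hence $Y_\lambda$ is
$\CAT(0)$, and $\lambda L_4$ contains no isometric copy of~$\Sp^1$, so the
vertex lies in no flat plane. The cone is homeomorphic to~$\R^4$. Away from the
vertex, its spaces of directions are suspensions of spaces of directions
of~$L_4$. Thus all iterated spaces of directions are spheres.

Suppose that the vertex is not obstructed for a sequence $\lambda_j\to1$. Then
each $Y_{\lambda_j}$ is a tangent cone of a Riemannian limit, whose dimension
is~$4$ by Theorem~\ref{thm:LN}. The cones $Y_{\lambda_j}$ converge to~$Y_1$, so
$Y_1$ is a limit cone by Observation~\ref{obs:blowup}. This contradicts
Corollary~\ref{cor:abelian} and Proposition~\ref{prop:sphere}.
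\end{proof}

\section{Simplices of centers of mass}
\label{sec:simplices}

In this section we prove Theorem~\ref{thm:main}. We keep the notation $M_i$,
$B_i$, $B$, $\eps_i$ of Section~\ref{sec:limits}, and we identify $E$
with~$\R^k$ so that $o$ is the origin.

Let $T\subset E$ be a regular simplex whose vertices $q_0,\dots,q_k$ are unit
vectors. Its inradius is $\rho=1/k$. Let $T'\subset T$ be the closed ball of
radius $\rho/2$ around~$o$, and put
$$c=\rho^2/400.$$
We write $w_0(q),\dots,w_k(q)$ for the barycentric coordinates of $q\in T$. On
$T'$ they are bounded away from zero.

Choose points $z_0,\dots,z_k\in B_i$ with $d(z_j,q_j)\le\eps_i$. For $q\in T$
define functions on $B_i$ by
$$f_j=\tfrac12\,d(z_j,\cdot)^2,\qquad f_q=\sum_{j=0}^k w_j(q)\,f_j .$$
These objects, and the ones derived from them below, depend on~$i$. We suppress
the index and always assume that $i$ is large.

The function $f_q$ is smaller at $p_i$ than anywhere on $\partial B_i$. By~(H1)
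it has a unique minimum point $x(q)$, which lies in the interior of $B_i$ and
depends smoothly on~$q$. Let $m(q)$ be the minimum value. Integrating the
Hessian bound of~(H1) along the geodesic between $x(q)$ and~$y$ gives
\begin{equation}
\label{eq:convex}
\tfrac14\,d(y,x(q))^2\ \le\ f_q(y)-m(q)\ \le\ |\nabla f_q(y)|^2
\qquad\text{for all }y\in B_i .
\end{equation}
We will work with the two functions
$$\varphi(y)=f_o(y)-m(o),\qquad h(y)=\min_{q\in T}\bigl(f_q(y)-m(q)\bigr).$$
Both are nonnegative and $12$--Lipschitz. The first vanishes exactly at $x(o)$,
and the second exactly on $x(T)$.

Define $\bar f_q,\bar m,\bar\varphi,\bar h$ on $B$ by the same formulas, with
$q_j$ in place of~$z_j$. If $y'$ is the nearest point of $E$ to $y\in B$, then
$d(y,q_j)^2\ge d(y,y')^2+|y'-q_j|^2$, since $Y$ is $\CAT(0)$. Averaging over
$j$ we obtain
\begin{equation}
\label{eq:limit}
\bar f_q(y)-\bar f_q(q)\ \ge\ \tfrac12\bigl(d(y,y')^2+|y'-q|^2\bigr)
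\ \ge\ \tfrac14\,d(y,q)^2 .
\end{equation}
Thus $\bar f_q$ has its minimum at~$q$, and $\bar h$ vanishes exactly on~$T$.

As $i\to\infty$, the functions $f_q,m,\varphi,h$ converge uniformly to their
barred counterparts. (For functions on~$B_i$, this means that the values at
points of $B_i$ and $B$ within $9\eps_i$ of each other become uniformly close.)
Applying the first inequality of~\eqref{eq:convex} to a point $y$ close to~$q$,
we see that $d(x(q),q)\to0$ uniformly on~$T$.

\begin{obs}
\label{obs:inside}
\begin{enumerate}
\item[(i)] If $\varphi(y)\le4c$ and $d(y,x(q))\le\rho/5$, then $q$ lies in the
interior of~$T'$.
\item[(ii)] The set $\{\bar\varphi\le 4c,\ \bar h>0\}$ is disjoint from~$E$.
\end{enumerate}
\end{obs}

Indeed, in~(i) we have $d(y,x(o))\le4\sqrt c=\rho/5$ by~\eqref{eq:convex}. Hence
$d(x(q),x(o))\le2\rho/5$, and $|q|<\rho/2$ for large~$i$. For~(ii), a point of
$E$ with $\bar\varphi\le4c$ lies within $\rho/5$ of~$o$ by~\eqref{eq:limit}, so
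it belongs to~$T$.

\medskip

The next lemma is the key point. It turns the flatness of $E$, which is visible
in $M_i$ only at a fixed scale, into infinitesimal information.

\begin{lemma}
\label{lem:independent}
For large $i$ and every $q\in T'$, the vectors $v_j=\nabla f_j(x(q))$, where
$j=0,\dots,k$, are affinely independent.
\end{lemma}

\begin{proof}
Write $w_j=w_j(q)$. Since $x(q)$ is a critical point of~$f_q$, we have
$\sum_jw_jv_j=0$. Together with $\sum_jw_j=1$, this gives
$$\sum_{j<l}w_jw_l\,|v_j-v_l|^2=\sum_jw_j\,|v_j|^2 .$$
For the same reason,
$$\sum_{j<l}w_jw_l\,|q_j-q_l|^2=\sum_jw_j\,|q_j-q|^2 .$$
Now $v_j=-\exp_{x(q)}^{-1}(z_j)$. Hence $|v_j|=d(x(q),z_j)$ tends to $|q_j-q|$,
and the difference of the right-hand sides tends to zero. On the other hand,
(H2) gives
$$|v_j-v_l|\le|q_j-q_l|+o(1)$$
for every pair $j,l$. All these estimates are uniform in~$q$, and the weights
$w_jw_l$ are bounded away from zero on~$T'$. Therefore $|v_j-v_l|$ tends to
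$|q_j-q_l|$ for every pair, uniformly on~$T'$. So for large $i$ the $v_j$ are
the vertices of an almost regular simplex.
\end{proof}

\begin{lemma}
\label{lem:embedded}
For large $i$ the following holds.
\begin{enumerate}
\item[(i)] The map $x\colon T'\to M_i$ is a smooth embedding. In particular,
$k\le n$.
\item[(ii)] The Hessian of $m$ is negative definite on~$T'$.
\item[(iii)] The restriction of $\varphi$ to $x(T')$ has no critical point
other than $x(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f_q$ depends affinely on~$q$. For $a\in\R^k$, its derivative in
the direction $a$ is $\dot f_a=\sum_ja_jf_j$, where $\sum_ja_j=0$, and the $a_j$
do not all vanish unless $a=0$. Fix $q\in T'$ and put
$u_a=\nabla\dot f_a(x(q))=\sum_ja_jv_j$. By Lemma~\ref{lem:independent}, we have
$u_a\ne0$ for $a\ne0$. Let $H$ be the Hessian of $f_q$ at $x(q)$, regarded as a
positive definite operator. Differentiating the identity $\nabla f_q(x(q))=0$ we
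get
\begin{equation}
\label{eq:dx}
dx(a)=-H^{-1}u_a .
\end{equation}

(i) By~\eqref{eq:dx}, the map $x$ is an immersion on~$T'$. If $x(q')=x(q)$, then
both $\nabla f_{q}$ and $\nabla f_{q'}$ vanish at this point. Hence
$u_{q'-q}=0$ and $q'=q$.

(ii) Since $m(q)=f_q(x(q))$ and $x(q)$ is critical for~$f_q$, we have
$dm(a)=\dot f_a(x(q))$. Differentiating once more, for $a\ne0$ we obtain
$$d^2m(a,a)=\langle u_a,dx(a)\rangle=-\langle u_a,H^{-1}u_a\rangle<0 .$$

(iii) Let $q\ne o$ and take $a=q$. Then $f_o=f_q-\dot f_a$, so
$\nabla\varphi(x(q))=-u_a$. By~\eqref{eq:dx},
$$d\varphi(dx(a))=\langle u_a,H^{-1}u_a\rangle>0 . \qedhere$$
\end{proof}

We now describe the complement of the simplex $x(T)$ near its center. Put
$$N=\{\varphi<2c,\ h>0\}=\{\varphi<2c\}\setminus x(T)\ \subset\ M_i .$$

\begin{lemma}
\label{lem:complement}
For large $i$, the set $N$ is homotopy equivalent to $\Sp^{n-k-1}$.
\end{lemma}

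\begin{proof}
Let $\Omega=\{\varphi<4c\}$ and $D=x(T)\cap\Omega$. By
Observation~\ref{obs:inside}(i) and Lemma~\ref{lem:embedded}(i), the set $D$ is
a smooth $k$--dimensional submanifold without boundary, closed in~$\Omega$.

There is a smooth vector field $Z$ on~$\Omega$, tangent to~$D$, with
$d\varphi(Z)>0$ away from $x(o)$. Near $x(o)$ we take the radial field of a
chart centered at $x(o)$ in which $D$ is a linear subspace. This works because
$x(o)$ is a nondegenerate minimum of~$\varphi$. Near the other points of $D$ a
suitable field exists by Lemma~\ref{lem:embedded}(iii). Off $D$ we take
$\nabla\varphi$, which does not vanish since $\varphi$ is strictly convex. We
glue these fields by a partition of unity, keeping the radial field in a
neighborhood of~$x(o)$.

The sets $\{\varphi\le t\}$ with $t<4c$ are compact. Hence along every
nonconstant trajectory of~$Z$ the function $\varphi$ increases through all
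values in $(0,4c)$. Such a trajectory crosses a fixed small coordinate sphere
around $x(o)$ exactly once. Recording the crossing point and the value
of~$\varphi$, we get a homeomorphism
$$\Omega\setminus\{x(o)\}\longrightarrow\Sp^{n-1}\times(0,4c).$$
Since $D$ is invariant under the flow, $D\setminus\{x(o)\}$ corresponds to
$\Sp^{k-1}\times(0,4c)$, where $\Sp^{k-1}$ is a great sphere. Thus $N$ is
homeomorphic to $(\Sp^{n-1}\setminus\Sp^{k-1})\times(0,2c)$.
\end{proof}

The set $N$ comes arbitrarily close to $x(T)$, so the map $g_i'$ need not take
it into $Y\setminus E$. We first have to push it away from $x(T)$, by an amount
independent of~$i$.

\begin{lemma}
\label{lem:push}
Let $\delta>0$ satisfy $24\sqrt\delta<c$. For large $i$ there is a continuous
map
$$P\colon N\longrightarrow\{\varphi<3c,\ h\ge\delta\}$$
which is the identity on $N\cap\{h\ge\delta\}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that $h$ is smooth on
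$W=\{\varphi<3c,\ 0<h<2\delta\}$, and that $|\nabla h|^2\ge h$ there.

Fix $y\in W$. The function $m$ is a minimum of affine functions of~$q$, so
$q\mapsto f_q(y)-m(q)$ is convex on~$T$. By~\eqref{eq:convex}, each of its
minimum points $q$ satisfies
$$d(y,x(q))\le2\sqrt{2\delta}<\rho/5 .$$
By Observation~\ref{obs:inside}(i), such a point lies in the interior of~$T'$.
There the function has positive definite Hessian, by
Lemma~\ref{lem:embedded}(ii). Hence the minimum point $q(y)$ is unique, and it
is smooth in~$y$ by the implicit function theorem. It follows that $h$ is smooth
on~$W$, and that $\nabla h(y)$ is the gradient of $f_{q(y)}$ at~$y$. The second
inequality of~\eqref{eq:convex} now reads $h(y)\le|\nabla h(y)|^2$.

\medskip\noindent\textbf{Step 2.} Let $y\in N$ with $h(y)<\delta$. We follow the
field $\nabla h/|\nabla h|^2$ from~$y$. Along the trajectory $h$ grows at unit
rate. By Step~1, the length travelled before $h$ reaches $\delta$ is at most
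$$\int_0^\delta\frac{dt}{\sqrt t}=2\sqrt\delta .$$
So $\varphi$ grows by at most $24\sqrt\delta<c$, and the trajectory stays in a
compact subset of~$W$. Therefore it is defined up to time $\delta-h(y)$. Let
$P(y)$ be its position at that time, and put $P(y)=y$ if $h(y)\ge\delta$. The
time tends to zero as $h(y)$ tends to~$\delta$, so $P$ is continuous.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{thm:main}.}
The inequality $k\le n$ is Lemma~\ref{lem:embedded}(i). Let
$A\subset Y\setminus E$ be compact and nonempty. The dilations of the cone
preserve $Y\setminus E$ and are homotopic to the identity on it. Hence we may
assume that $A\subset B$ and $\bar\varphi<c$ on~$A$. Since $A$ is disjoint
from~$T$, the function $\bar h$ is positive on~$A$. Choose $\delta>0$ with
$24\sqrt\delta<c$ and $2\delta<\min_A\bar h$.

Let $g_i$ and $g_i'$ be the maps of Lemma~\ref{lem:transfer}. By uniform
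convergence, for large $i$ we have
$$g_i(A)\subset N\cap\{h\ge\delta\},\qquad
g_i'\bigl(\{\varphi<3c,\ h\ge\delta\}\bigr)\subset\{\bar\varphi<4c,\ \bar h>0\}.$$
The last set lies in $Y\setminus E$ by Observation~\ref{obs:inside}(ii). With
$P$ as in Lemma~\ref{lem:push}, we thus obtain continuous maps
$$A\xrightarrow{\ g_i\ }N\xrightarrow{\ g_i'\circ P\ }Y\setminus E .$$
Since $P$ is the identity on $g_i(A)$, their composition is $g_i'\circ g_i$,
which moves points by at most $18\eps_i$. For large $i$ this is less than the
distance from $A$ to~$E$. The geodesic homotopy from the inclusion of $A$ to the
composition then avoids~$E$. Finally, $N$ is homotopy equivalent to
$\Sp^{n-k-1}$ by Lemma~\ref{lem:complement}. \hfill$\square$

\section{Final remarks and open problems}

\subsection{}
In dimensions $n\le3$, Theorem~\ref{C} adds nothing to Theorem~\ref{thm:LN},
since points and circles cannot be knotted in a sphere of dimension at most two.
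Thus $4$ is the first dimension in which our obstruction appears. We make no
claim about approximation in dimension~$3$, and we do not obtain a
characterization of Riemannian limits in any dimension.

\subsection{}
The idea of using a knotted square in a flag $3$--sphere is due to Davis,
Januszkiewicz and Lafont~\cite{DJL}. In their argument a Riemannian metric of
nonpositive curvature would contain a totally geodesic flat, by the flat torus
theorem, and such a flat is unknotted at infinity. Theorem~\ref{thm:main} can be
viewed as a version of the last fact which is stable under Gromov--Hausdorff
convergence. It needs no group action, and this is why it applies to spheres and
to $\CAT(-1)$ manifolds.

\subsection{}
The map $q\mapsto x(q)$ is built from the Riemannian center of mass
(see~\cite{Kar}), and is a \emph{barycentric simplex} in the sense of
Kleiner~\cite{Kle}. Criteria for such simplices to be nondegenerate under a
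two-sided curvature bound are given in~\cite{DVW}. In
Lemma~\ref{lem:independent} the flatness of the limit takes the place of the
lower bound. The set $x(T)$ is also the Pareto set of the functions
$f_0,\dots,f_k$, and formula~\eqref{eq:dx} is familiar from that theory
(cf.~\cite{Sma}).

\subsection{}
Corollary~\ref{cor:stable} comes from a compactness argument, and gives no
estimate on~$\lambda$. How long must a knotted closed geodesic in a space of
directions of a $4$--dimensional Riemannian limit be? The F\'ary--Milnor
theorem, and the embeddedness of minimal discs bounded by curves of total
curvature less than~$4\pi$ \cite{EWW}, suggest that the threshold is~$4\pi$, at
least for knots which are not slice. We have not proved this. Our argument uses
the equality case in Lemma~\ref{lem:independent}, and does not seem to extend
that far.

\subsection{}
Theorem~\ref{C} determines only the homotopy type of the complement. It would be
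interesting to know whether, in a Riemannian limit, the pair $(\Sigma_xX,S)$ is
always homeomorphic to the standard pair $(\Sp^{n-1},\Sp^{k-1})$.

\end{document}
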